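\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Module isomorphism in positive characteristic]{Undecidability of module isomorphism\\ in positive characteristic}
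\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether two finitely presented modules over $\FF_p[z_1,\ldots,z_5]$ are isomorphic. One family of instances works for every prime $p$, and indeed for every nonzero commutative coefficient ring. Moreover, we show that for a suitable $N$ the group $\SL_N(\FF_p[z_1,\ldots,z_4])$ has unsolvable conjugacy problem, even for elements of finite order. From the same construction we deduce that topological and measurable conjugacy of mixing abelian group shifts on $\ZZ^4$ are undecidable, and that so is isomorphism of finitely presented metabelian groups whose derived subgroup has exponent $p$.
\end{abstract}

\maketitle

\section{Introduction}

Gr\"obner bases make it possible to compute all homomorphisms between two finitely presented modules over a polynomial ring. They do not tell us whether one of these homomorphisms is invertible. This is the isomorphism problem for modules, and it underlies the classical questions of equivalence and similarity of polynomial matrices.

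In one variable over a field, the problem is solved by the Smith normal form. Chistov, Ivanyos and Karpinski \cite{CIK97} gave efficient algorithms for modules of finite dimension, and Grunewald and Segal \cite{GS80} showed that simultaneous similarity of integer matrices is decidable. Grunewald and Iyudu \cite{GI08} solved the conjugacy problem in $\GL_2(\FF_q[z])$, see also \cite[Problem 7.4]{EHO19}. In several variables, there are criteria for special classes of matrices to be equivalent to their Smith form, see \cite{LRWX26} and its references. As far as we know, the literature contains neither a general algorithm nor a proof that none exists.

We prove that there is no algorithm in five variables, whatever the characteristic (Theorem~\ref{thm:main}). Three variables suffice for simultaneous similarity of matrices, and four for similarity of single matrices (Corollary~\ref{cor:conjugacy}). In Section~\ref{sec:equations}, we express the halting problem through linear equations in which some unknowns may involve only $x$ and others only $y$. Homomorphisms of modules cannot be subjected to such a restriction, since they may be multiplied by arbitrary polynomials. Isomorphisms can, because a unit of a polynomial ring over a domain is constant. In Section~\ref{sec:units}, we exhibit noncommutative domains with enough units to make use of this, and in Section~\ref{sec:modules} we assemble the modules.

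The last two sections treat applications which need positive characteristic. Section~\ref{sec:shifts} concerns group shifts and group cellular automata. Many properties that are undecidable for general shifts and automata are decidable for these \cite{BK23,CDM26}. Conjugacy of general reversible cellular automata in the plane is undecidable by work of Jalonen and Kari \cite{JK19}. We show that in dimension three the group structure does not help, even if the conjugacy is only required to be measurable. Section~\ref{sec:groups} concerns the isomorphism problem for finitely presented metabelian groups, which is Problem (M1) in \cite{BMS02}, see also \cite{BCR94,BMO12}. Undecidability for solvable groups of derived length three goes back to \cite{BGS85}. We obtain it for metabelian groups that have elementary abelian derived subgroup and are all finite extensions of one group.

\section{Reducing counter machines to linear equations}\label{sec:equations}

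In this section, we construct one system of linear equations with a variable right-hand side whose solvability in separated variables is undecidable. For the applications it is important that admitting rational functions as solutions makes no difference.

A \emph{two-counter machine} has states $0,\ldots,\ell-1$ and two counters with values in $\NN$. It halts in state $0$. Every other state $q$ addresses one of the counters and carries one of two instructions. An \emph{increment} raises the counter by one and passes to a state $q'$. A \emph{test} lowers the counter by one and passes to a state $q'$ if the counter is positive, and passes to a state $q''$ otherwise.

\begin{theorem}[\cite{Min61}]\label{thm:minsky}
There is a two-counter machine for which the set of configurations from which it halts is not recursive.
\end{theorem}

\begin{convention}
We fix such a machine throughout, and put
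\[ P:=6\ell,\qquad W:=\{i\mid 0\leq i<P,\ \ell\nmid i\}. \]
\end{convention}

Following Conway \cite{Con72}, we turn the machine into a function of Collatz type, see \cite{Sap15} for this and for other uses of counter machines in algebra. The additional factor $5$ below forces all trajectories to grow quickly.

\begin{definition}[transition function]
Write $n\in\ZZ$ as $n=\ell w+q$ with $0\leq q<\ell$. If $q=0$, then $g(n)$ is undefined. Otherwise let $\pi=2$ or $\pi=3$, according to whether $q$ addresses the first or the second counter, and put
\[
g(n):=\begin{cases}
\ell\cdot 5\pi w+q' & \text{for an increment},\\
\ell\cdot 5w/\pi+q' & \text{for a test, if }\pi\mid w,\\
\ell\cdot 5w+q'' & \text{for a test, if }\pi\nmid w.
\end{cases}
\]
Let $E$ be the set of all $n\geq\ell$ whose trajectory $n,g(n),g^2(n),\ldots$ terminates.
\end{definition}

\begin{lemma}\label{lem:g}
The function $g$ is defined precisely on $W+P\ZZ$, and there the following hold.
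\begin{enumerate}
\item For $i\in W$ there is an integer $P_i>0$ with $g(i+Pj)=g(i)+P_ij$ for all $j\in\ZZ$.
\item If $n<\ell$, then $g(n)<\ell$. If $n\geq\ell$, then $g(n)>n$. Moreover, $g(n)-n\to\infty$ for $n\to\infty$.
\item The set $E$ is not recursive.
\end{enumerate}
\end{lemma}

\begin{proof}
The case distinction depends only on $q$ and on $w$ modulo $6$, which gives (1). The function replaces $w$ by an integer $w'=cw$ with $c\geq 5/3$. Thus $w\leq0$ implies $w'\leq0$, while $w\geq1$ implies $w'>w$. Together with $g(n)-n\geq\ell(w'-w)-(\ell-1)$, this gives (2). On the numbers $\ell\cdot2^{n_1}3^{n_2}5^j+q$, the function performs one step of the machine on the configuration $(q,n_1,n_2)$ and raises $j$ by one. Hence (3) follows from Theorem~\ref{thm:minsky}.
\end{proof}

\begin{definition}[linear system, separated vectors]\label{def:system}
Put $S:=\ZZ[x^{\pm1},y^{\pm1}]$, and $S_k:=k(x)\otimes_kk(y)$ for a field $k$. For $n\geq\ell$, consider the equations
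\begin{align}
a_i-f_i-(y-x^P)\,c_i&=0\qquad(0\leq i<P),\label{eq:1}\\
a_i'-f_i-(y-x^{P_i})\,c_i'&=0\qquad(i\in W),\label{eq:2}\\
\sum_{0\leq i<P}x^ia_i-\sum_{i\in W}x^{g(i)}a_i'&=x^n.\label{eq:3}
\end{align}
The unknowns $a_i,a_i'$ have \emph{type $x$}, the $f_i$ have \emph{type $y$}, and the $c_i,c_i'$ have \emph{type $0$}. Let $d$ be the number of equations and $r$ the number of unknowns. We write the system as
\[ V\mathbf b=x^n\mathbf e, \]
where $V\in S^{d\times r}$ does not depend on $n$ and $\mathbf e$ is the last unit vector.

A vector in $S^r$ is \emph{separated} if its entries of type $x$ lie in $\ZZ[x^{\pm1}]$ and its entries of type $y$ lie in $\ZZ[y^{\pm1}]$. A vector in $S_k^r$ is \emph{separated} if these entries lie in $k(x)$ and $k(y)$ respectively.
\end{definition}

\begin{remark}\label{rem:minor}
The $d$ columns of $V$ belonging to the $a_i$, the $a_i'$ and $f_0$ form a matrix of determinant $\pm1$. Indeed, since $0\notin W$, they form a triangular system: \eqref{eq:1} and \eqref{eq:2} determine $a_i$ and $a_i'$ for $i\neq0$, then \eqref{eq:3} determines $a_0$, and then \eqref{eq:1} determines $f_0$. In particular, the system always has a solution that is not separated, namely $a_0=f_0=x^n$ with all other unknowns zero.
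\end{remark}

The next proof describes trajectories by a functional equation for their generating series, as Berg and Meinardus \cite{BM94} did for the $3n+1$ problem.

\begin{proposition}\label{prop:equations}
For any $n\geq\ell$ and any field $k$, the following are equivalent:
\begin{enumerate}
\item $n\in E$,
\item $V\mathbf b=x^n\mathbf e$ has a separated solution in $S^r$,
\item $V\mathbf b=x^n\mathbf e$ has a separated solution in $S_k^r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Any Laurent series $F$ in $x$ can be written uniquely as $F=\sum_{0\leq i<P}x^iF_i(x^P)$. Put
\[ \Theta F:=\sum_{i\in W}x^{g(i)}F_i(x^{P_i}). \]
By Lemma~\ref{lem:g}~(1), the operator $\Theta$ replaces each monomial $x^j$ by $x^{g(j)}$, or by $0$ if $g(j)$ is undefined.

(1)$\Rightarrow$(2). Let $F=x^n+x^{g(n)}+\ldots\in\ZZ[x]$ be the sum over the trajectory of $n$, so that $F-\Theta F=x^n$. Put $f_i:=F_i(y)$, $a_i:=F_i(x^P)$ and $a_i':=F_i(x^{P_i})$. Then \eqref{eq:3} holds. Moreover, $a_i-f_i$ is divisible by $y-x^P$ and $a_i'-f_i$ is divisible by $y-x^{P_i}$, which provides $c_i$ and $c_i'$.

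(2)$\Rightarrow$(3) is clear.

(3)$\Rightarrow$(1). For $j>0$, substituting $x^j$ for $y$ defines a homomorphism of $k(x)$-algebras $S_k\to k(x)$. Hence \eqref{eq:1} and \eqref{eq:2} give $a_i=f_i(x^P)$ and $a_i'=f_i(x^{P_i})$. By \eqref{eq:3}, the rational function $F:=\sum_ix^if_i(x^P)\in k(\!(x)\!)$ satisfies $F-\Theta F=x^n$.

By Lemma~\ref{lem:g}~(2), this equation remains true if we delete the finitely many terms of $F$ of degree less than $\ell$. On $x^\ell k[[x]]$, the operator $\Theta$ strictly raises the order. Therefore
\[ F=\sum_{j\geq0}\Theta^jx^n=x^n+x^{g(n)}+x^{g^2(n)}+\ldots. \]
If the trajectory were infinite, then $F$ would have infinitely many terms, with gaps tending to infinity. This is impossible, because the coefficients of a rational series eventually satisfy a linear recurrence.
\end{proof}

\section{Expressing separated variables through units}\label{sec:units}

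We now show that separated vectors can be read off from units of algebras which are finite over a single polynomial ring. The algebras that matter are quaternion orders. They are domains, but modulo a parameter $t$ they acquire an ideal of square zero, on which multiplication of units becomes addition.

\begin{convention}\label{con:rings}
Put $R:=\ZZ[s^{\pm1},x^{\pm1},y^{\pm1}]$ and $t:=1-s$. We write $b\mapsto\bar b$ for the projection $R\to R/tR=S$. The ring $R$ is free of rank $8$ over the polynomial ring
\[ A:=\ZZ[z_1,z_2,z_3],\qquad z_1:=s+s^{-1}-1,\quad z_2:=x+x^{-1},\quad z_3:=y+y^{-1}. \]
For a field $k$, define the $A$-algebra
\[ A_k:=k[[z_1-1]]\otimes_kk(z_2)\otimes_kk(z_3). \]
For $A$-modules, a subscript $k$ denotes the tensor product with $A_k$ over $A$. Since $z_1-1=t^2/s$, we have
\[ R_k=k[[t]]\otimes_kk(x)\otimes_kk(y). \]
In particular, $t$ is not a zero divisor in $R_k$, and $R_k/tR_k$ is the ring $S_k$ of Definition~\ref{def:system}.
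\end{convention}

\begin{definition}[algebras of the three types]
Let $\sigma_x$ be the involution of $R$ that inverts $x$ and fixes $s$ and $y$. Define $\sigma_y$ analogously, and let $\sigma_0$ be the identity. For $\tau\in\{x,y,0\}$, let $\Lambda_\tau:=R\oplus RJ$ be the $A$-algebra given by
\[ Ja=\sigma_\tau(a)J\quad\text{for }a\in R,\qquad
J^2=\begin{cases}t&\text{if }\tau\in\{x,y\},\\0&\text{if }\tau=0.\end{cases} \]
On the two-sided ideal $\fJ_\tau:=tR\oplus RJ$, define
\[ \beta:\fJ_\tau\longrightarrow S,\qquad ta+bJ\longmapsto\bar b. \]
\end{definition}

The coefficient of $J$ in $(ta+bJ)(ta'+b'J)$ is $t(ab'+b\sigma_\tau(a'))$, so $\beta$ vanishes on $\fJ_\tau^2$. Consequently, $1+\xi\mapsto\beta(\xi)$ is a homomorphism from the group of units in $1+\fJ_\tau$ to the additive group of $S$.

\begin{example}\label{ex:units}
In $\Lambda_x$ we have $(x^iJ)^2=t$ for all $i\in\ZZ$, and hence
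\[ (1+x^iJ)(1-x^iJ)=1-t=s. \]
Thus $1+x^iJ$ is a unit of $\Lambda_x$. Likewise, $1+y^iJ$ is a unit of $\Lambda_y$. In $\Lambda_0$, the element $1+bJ$ is a unit for every $b\in R$.
\end{example}

\begin{lemma}\label{lem:constant}
Let $k$ be algebraically closed, and put $D:=k[[t]]\otimes_kk(x)$ and $\Delta:=D\oplus DJ\subseteq(\Lambda_x)_k$. Then every unit of $(\Lambda_x)_k$ is of the form $\mu\delta$ with $\mu\in k(y)^\times$ and $\delta\in\Delta$.
\end{lemma}

\begin{proof}
We first show that $\Delta$ has no zero divisors. The ring $D$ is a localization of $k[[t]][x]$, so it is factorial, and $t$ is a prime element of it fixed by $\sigma:=\sigma_x$. For $a,b\in D$ we have
\[ (\sigma(a)-bJ)(a+bJ)=a\sigma(a)-t\,b\sigma(b). \]
Unless they vanish, the first term on the right has even order in $t$ and the second has odd order. So every nonzero element of $\Delta$ has a nonzero left multiple in $D$. As $\Delta$ is a free left $D$-module, the claim follows.

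Now let $\gamma$ be a unit of $(\Lambda_x)_k=\Delta\otimes_kk(y)$. Clearing denominators and removing linear factors, we may write $\gamma=\mu\delta$ and $\gamma^{-1}=\mu'\delta'$, where $\mu,\mu'\in k(y)^\times$ and where $\delta,\delta'\in\Delta[y]$ vanish at no point of $k$. The product $\delta\delta'$ lies in $\Delta[y]\cap k(y)=k[y]$. Since $\Delta$ has no zero divisors, this polynomial has no root in $k$, so it is constant. For the same reason, degrees in $y$ add under multiplication. Hence $\delta\in\Delta$.
\end{proof}

\begin{definition}
Let $\tau_1,\ldots,\tau_r$ be the types of the unknowns in Definition~\ref{def:system}. Put $\fJ:=\fJ_{\tau_1}\times\cdots\times\fJ_{\tau_r}$, and define $\beta:\fJ\to S^r$ entry by entry. Let
\[ \Gamma:=A\oplus\fJ \]
be the $A$-algebra obtained from $\fJ$ by adjoining an identity element, and set
\[ U:=\{\xi\in\fJ\mid1+\xi\in\Gamma^\times\},\qquad U(k):=\{\xi\in\fJ_k\mid1+\xi\in\Gamma_k^\times\}. \]
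\end{definition}

\begin{proposition}\label{prop:units}
Every separated vector in $S^r$ lies in $\beta(U)$. If $k$ is algebraically closed, then every vector in $\beta(U(k))\subseteq S_k^r$ is separated.
\end{proposition}

\begin{proof}
The inverse of a unit that is congruent to $1$ modulo an ideal is again congruent to $1$. Hence $\xi$ lies in $U$ if and only if $1+\xi_j$ is a unit of $\Lambda_{\tau_j}$ for each $j$, and likewise for $U(k)$. We may therefore argue entry by entry.

By Example~\ref{ex:units}, the additive group of values of an entry contains all powers of $x$ for type $x$, all powers of $y$ for type $y$, and all of $S$ for type $0$. This proves the first claim.

For the second, it suffices by symmetry to consider a unit $1+ta+bJ$ of $(\Lambda_x)_k$. By Lemma~\ref{lem:constant}, it equals $\mu(a'+b'J)$ with $\mu\in k(y)^\times$ and $a',b'\in D$. Reducing modulo $t$, we get $1=\mu\bar a'$ and $\bar b=\mu\bar b'$ with $\bar a',\bar b'\in k(x)$. Thus $\bar b=\bar b'/\bar a'\in k(x)$.
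\end{proof}

\section{Construction of the modules}\label{sec:modules}

In this section, we prove the main theorem. There are two steps:
\begin{enumerate}
\item We build modules over a subalgebra of $\Gamma$ which are free of rank one precisely if the linear system has a separated solution.
\item We replace the action of that algebra by the action of two commuting variables.
\end{enumerate}
The first step is an explicit case of Milnor patching \cite[\S2]{Mil71}. That a shortage of units over a noncommutative polynomial ring can prevent freeness is familiar from the example of Ojanguren and Sridharan \cite{OS71}.

\begin{definition}
Let $\fK$ be the kernel of $V\circ\beta:\fJ\to S^d$. It contains $\fJ^2$, so it is a two-sided ideal of $\Gamma$. Put $\Omega:=A\oplus\fK$, and for $\eta\in\fJ$ define the left $\Omega$-module
\[ L(\eta):=A(1+\eta)\oplus\fK\subseteq\Gamma. \]
For $n\geq\ell$, let $\eta_n\in\fJ$ have the entry $x^nJ$ at the positions of $a_0$ and $f_0$, and zero elsewhere. Then $V\beta(\eta_n)=x^n\mathbf e$ by Remark~\ref{rem:minor}. We also put $\eta_*:=0$, so that $L(\eta_*)=\Omega$.
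\end{definition}

\begin{lemma}\label{lem:basis}
The $A$-module $\fK$ is free of rank $m:=16r$. For every field $k$, the module $\fK_k$ is the kernel of $V\circ\beta:\fJ_k\to S_k^d$.
\end{lemma}

\begin{proof}
Regard $V$ as a matrix over $R$. By Remark~\ref{rem:minor}, appending suitable unit vectors as rows turns it into a matrix $\widetilde V\in\GL_r(R)$. Write the elements of $\fJ$ as $t\mathbf a+\mathbf bJ$ with $\mathbf a,\mathbf b\in R^r$, and use $\mathbf a$ and $\widetilde V\mathbf b$ as coordinates. Then $\fK$ is defined by the condition that $t$ divides the first $d$ entries of $\widetilde V\mathbf b$. This gives an explicit $R$-basis with $2r$ elements. As $t$ is not a zero divisor in $R_k$, the same elements form an $R_k$-basis of the kernel in $\fJ_k$.
\end{proof}

\begin{lemma}\label{lem:free}
We have $L(\eta)\cong\Omega$ if and only if $\eta+\fK$ meets $U$. Likewise, we have $L(\eta)_k\cong\Omega_k$ if and only if $\eta+\fK_k$ meets $U(k)$.
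\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basis}, $L(\eta)_k$ is the submodule $A_k(1+\eta)\oplus\fK_k$ of $\Gamma_k$. So the following argument proves both statements.

$\Leftarrow$ Let $\xi\in U\cap(\eta+\fK)$ and $\gamma:=1+\xi$. Right multiplication by $\gamma$ is injective and $\Omega$-linear, and it maps $\Omega$ onto
\[ A\gamma+\fK\gamma=A\gamma+\fK=L(\eta). \]

$\Rightarrow$ Let $L(\eta)=\Omega\gamma$. The left ideal $\Gamma\gamma$ contains $1+\eta$ and $\eta^2\in\fK$, hence also $(1-\eta)(1+\eta)+\eta^2=1$. Right multiplication by $\gamma$ is thus a surjective endomorphism of the finite free $A$-module $\Gamma$. It is therefore bijective, and $\gamma$ is a unit. Write $\gamma=\alpha(1+\eta)+\kappa$ with $\alpha\in A$ and $\kappa\in\fK$. Projecting to $\Gamma/\fJ=A$ shows that $\alpha$ is a unit. Hence $\eta+\alpha^{-1}\kappa\in U$.
\end{proof}

\begin{algorithm}[Tuple]\label{alg:tuple}\

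\noindent\textbf{Input:} An integer $n\geq\ell$, or $n=*$.

\noindent\textbf{Output:} An $m$-tuple $T_n$ of square matrices of size $m+1$ over $A$.
\begin{enumerate}
\item Take the $A$-basis $\kappa_1,\ldots,\kappa_m$ of $\fK$ obtained by multiplying the $R$-basis from the proof of Lemma~\ref{lem:basis} by the eight squarefree monomials in $s,x,y$.
\item For each $i$, compute the matrix $T_{n,i}$ of left multiplication by $\kappa_i$ on $L(\eta_n)$ in the basis $1+\eta_n,\kappa_1,\ldots,\kappa_m$.
\item Return $T_n:=(T_{n,1},\ldots,T_{n,m})$.
\end{enumerate}
\end{algorithm}

We call two tuples $T,T'$ \emph{similar} over a ring if there is an invertible matrix $\varphi$ over that ring with $\varphi T_i=T_i'\varphi$ for all $i$.

\begin{theorem}\label{thm:tuples}
If $n\in E$, then $T_n$ and $T_*$ are similar over $A$. Conversely, if they are similar over $A_k$ for some field $k$, then $n\in E$.
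\end{theorem}

\begin{proof}
The $\kappa_i$ generate $\Omega$ as an $A$-algebra, so similarity over $A$ means that $L(\eta_n)\cong\Omega$. By Lemma~\ref{lem:free}, this holds if and only if $V\beta(\xi)=x^n\mathbf e$ for some $\xi\in U$. If $n\in E$, such a $\xi$ exists by Propositions~\ref{prop:equations} and~\ref{prop:units}.

For the converse, we may replace $k$ by its algebraic closure. Lemmas~\ref{lem:basis} and~\ref{lem:free} provide $\xi\in U(k)$ with $V\beta(\xi)=x^n\mathbf e$. The vector $\beta(\xi)$ is separated by Proposition~\ref{prop:units}, so $n\in E$ by Proposition~\ref{prop:equations}.
\end{proof}

For the second step, we need a version over rings of the observation of Gelfand and Ponomarev \cite{GP69} that pairs of commuting matrices encode arbitrary tuples. We also allow one of the two new variables to be traded for a prime $p$. Relating a prime to a variable in this way, and recovering data over the residue field from initial forms, is a technique found in \cite[Section 2]{MR16}.

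\begin{definition}[module of a tuple]\label{def:MT}
Let $B$ be a commutative ring, $L$ a free $B$-module of finite rank, and $T=(T_1,\ldots,T_m)$ a tuple of endomorphisms of $L$. Put $\fn:=\langle u,v\rangle\subseteq B[u,v]$. Let $K(T)\subseteq L[u,v]$ be the submodule generated by $\fn^{m+1}L$ and the elements
\[ \rho_i(\lambda):=u^iv^{m-i}\lambda-v^mT_i\lambda\qquad(1\leq i\leq m,\ \lambda\in L). \]
We set $M(T):=L[u,v]/K(T)$. It is presented by the matrix $\Pi(T)$ that consists of one row of blocks, namely $u^iv^{m-i}I-v^mT_i$ for $1\leq i\leq m$ and $u^iv^{m+1-i}I$ for $0\leq i\leq m+1$.
\end{definition}

\begin{lemma}\label{lem:MT}
Let $T,T'$ be two such tuples.
\begin{enumerate}
\item As a $B[v]$-module,
\[ M(T)\cong L[v]/v^{m+1}L[v]\ \oplus\ \bigoplus_{i=1}^{m-1}L[v]/v^{m-i}L[v], \]
where the first summand is generated by the image of $L$. In particular, $M(T)$ is free over $B$, of a rank independent of $T$.
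\item Let $C$ be either $B[u,v]$, or a flat commutative algebra over $B[u,v]/\langle v-p\rangle$ for a prime $p$ that is not a zero divisor in $B$. If $C\otimes_{B[u,v]}M(T)\cong C\otimes_{B[u,v]}M(T')$, then $T$ and $T'$ are similar over $C/\fn C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\lambda$ run through a basis of $L$. The elements $v^j\lambda$ with $j\leq m$, together with the elements $v^j(u^i\lambda-v^iT_i\lambda)$ with $i\geq1$ and $i+j\leq m$, form a $B$-basis of $L[u,v]/\fn^{m+1}L$. The image of $K(T)$ is spanned by those of the second kind with $i+j=m$.

(2) Put $X:=C\otimes M(T)$, so that $X/\fn X=(C/\fn C)\otimes_BL$. As $\fn^{m+1}X=0$, multiplication by $u^iv^{m-i}$ induces a map $\mu_i:X/\fn X\to X$. The map $\mu_0$ is injective. For $C=B[u,v]$ and $C=B[u,v]/\langle v-p\rangle$ this follows from (1), and flat extensions preserve it. Hence $T_i$ is the only endomorphism of $X/\fn X$ with $\mu_i=\mu_0\circ T_i$. Any isomorphism commutes with the $\mu_i$, so its reduction modulo $\fn$ intertwines $T$ and $T'$.
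\end{proof}

\begin{theorem}\label{thm:main}
Consider the computable family of modules $M_n:=M(T_n)$ over $\ZZ[z_1,z_2,z_3,u,v]$. For any $n\geq\ell$, any nonzero commutative ring $k$ and any prime $p$, the following are equivalent:
\begin{enumerate}
\item $n\in E$,
\item the matrices $\Pi(T_n)$ and $\Pi(T_*)$ are equivalent over $k[z_1,z_2,z_3,u,v]$,
\item $k\otimes_\ZZ M_n\cong k\otimes_\ZZ M_*$ over $k[z_1,z_2,z_3,u,v]$,
\item $M_n/(v-p)M_n\cong M_*/(v-p)M_*$ over $(\ZZ/p^{m+1})[z_1,z_2,z_3,u]$.
\end{enumerate}
In particular, isomorphism of finitely presented modules is undecidable in five variables over $k$ and in four variables over $\ZZ/p^{m+1}$, even if one of the two modules is fixed.
\end{theorem}

\begin{proof}
If $n\in E$, then Theorem~\ref{thm:tuples} gives a similarity $\varphi$ over $A$, and
\[ \varphi\cdot\Pi(T_n)=\Pi(T_*)\cdot\diag(\varphi,\ldots,\varphi). \]
So (1) implies (2) and (4). Clearly, (2) implies (3).

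If (3) holds, then it also holds for a residue field of $k$, so we may assume that $k$ is a field. By Lemma~\ref{lem:MT}~(2), the tuples are similar over $k[z_1,z_2,z_3]$ and hence over $A_k$. If (4) holds, the same lemma makes them similar over $A/pA$ and hence over $A_{\FF_p}$. In both cases $n\in E$ by Theorem~\ref{thm:tuples}. The last statement follows from Lemma~\ref{lem:g}~(3).
\end{proof}

By Lemma~\ref{lem:MT}~(1), condition (3) can also be read as the similarity of two pairs of commuting nilpotent matrices over $k[z_1,z_2,z_3]$. One more variable allows us to use a single matrix. A reduction of this kind for analytic matrices is due to Friedland \cite{Fri80}.

\begin{corollary}\label{cor:conjugacy}
There are an integer $N$ and a computable family of unipotent matrices $Y_n\in\SL_N(\ZZ[z_1,z_2,z_3,u])$ with the following property. For every nonzero commutative ring $k$, the matrices $Y_n$ and $Y_*$ are conjugate in $\SL_N(k[z_1,z_2,z_3,u])$ if and only if $n\in E$. The same holds for $\GL_N$.
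\end{corollary}

\begin{proof}
Prefix all tuples $T_n$ with the three matrices $0,I,0$. This does not affect similarity. Within this proof, $m$ denotes the new length, which is odd. For any such tuple $T$ over a ring $B$, consider the graded module
\[ X(T):=K(T)/v^{m+3}L[u,v]. \]
If $\lambda$ runs through a basis of $L$, then the elements
\[ \rho_1(\lambda),\ \ldots,\ \rho_m(\lambda),\quad uv^m\lambda,\quad v^{m+1}\lambda,\quad v^{m+2}\lambda \]
form a $B[u]$-basis of $X(T)$. Indeed, they span because $u^{i+1}v^{m-i}\lambda=u\rho_i(\lambda)+uv^mT_i\lambda$, and their terms of lowest degree in $v$ show that they are independent. Let $Y_n$ be the matrix of multiplication by $1+v$ on $X(T_n)$ in this basis, for $B=A$.

If $n\in E$ and $\varphi$ is a similarity over $A$, then the block diagonal matrix with $m+3$ blocks $\varphi$ conjugates $Y_n$ to $Y_*$. Its determinant is $(\pm1)^{m+3}=1$.

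For the converse, we may assume that $k$ is a field. Put $B:=k[z_1,z_2,z_3]$, and write $T,T'$ for the images of $T_n,T_*$ over $B$. A conjugating matrix in $\GL_N$ is an isomorphism $X(T)\to X(T')$ of $B[u,v]$-modules. Both modules are generated in degree $m$, since $T_1=0$ and $T_2=I$ give
\[ uv^m\lambda=v\rho_1(\lambda),\qquad v^{m+1}\lambda=u\rho_1(\lambda)-v\rho_2(\lambda). \]
Passing to the associated graded modules of the $\fn$-adic filtrations, we thus obtain a graded isomorphism $\psi:X(T)\to X(T')$.

In degrees $m+1$ and $m+2$, both modules agree with $L[u,v]$. For $\lambda\in L$, the forms $F_j:=\psi(u^jv^{m+1-j}\lambda)$ of degree $m+1$ therefore satisfy $uF_j=vF_{j+1}$ in $L[u,v]$. It follows that $v^{m+1}$ divides $F_0$, and then that $F_j=u^jv^{m+1-j}\varphi(\lambda)$ for one element $\varphi(\lambda)\in L$. So in degree $m+1$, the map $\psi$ applies a $B$-linear map $\varphi$ to each coefficient, and $\varphi$ must be bijective. Multiplication by $u$ is injective on the elements of degree $m$, so the same description holds in degree $m$. Applying $\psi$ to $\rho_i(\lambda)$ shows that $v^m(T_i'\varphi-\varphi T_i)\lambda\in K(T')$. By Lemma~\ref{lem:MT}~(1), this means $T_i'\varphi=\varphi T_i$. Hence $n\in E$ by Theorem~\ref{thm:tuples}.
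\end{proof}

\begin{example}[finite fields]
The group $\SL_N(\FF_p[z_1,z_2,z_3,u])$ is generated by elementary matrices \cite{Sus77}, and hence finitely generated. A word representing $Y_n$ can thus be found by enumeration. Unipotent matrices in characteristic $p$ have finite order, so the conjugacy problem of this group is unsolvable already for elements of finite order.
\end{example}

\begin{remark}[local invariants]
The tuples $T_n$ and $T_*$ are similar over $A_{\mathfrak q}$ for every $n$ and every prime ideal $\mathfrak q$ of $A$. If $z_1-1\notin\mathfrak q$, then $t$ becomes a unit, so $\fK_{\mathfrak q}=\fJ_{\mathfrak q}$ and $L(\eta_n)_{\mathfrak q}=\Omega_{\mathfrak q}$. Otherwise $t$ lies in the Jacobson radical of $R_{\mathfrak q}$. The nonzero entries of $\eta_n^2$ are $t$ and $tx^{2n}$, so $1+\eta_n$ becomes a unit, and the proof of Lemma~\ref{lem:free} applies. Consequently, neither Fitting ideals nor any other local invariants distinguish the modules $M_n$.
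\end{remark}

\begin{remark}[fewer variables]
Our results do not decide the isomorphism problem for modules over $\FF_p[z_1,\ldots,z_j]$ with $2\leq j\leq4$.
\end{remark}

\section{Consequences for group shifts}\label{sec:shifts}

Pontryagin duality turns modules killed by a power of $p$ into symbolic dynamical systems. In this section, we use it to transfer Theorem~\ref{thm:tuples} to dynamics.

An \emph{abelian group shift} on $\ZZ^d$ is a closed shift-invariant subgroup of $H^{\ZZ^d}$, where $H$ is a finite abelian group. We equip it with its Haar measure. A \emph{reversible additive cellular automaton} on $H^{\ZZ^3}$ is a continuous group automorphism commuting with the shifts. Together with the shifts it generates an action of $\ZZ^4$, which can be identified with the group shift of its space-time diagrams. To control conjugacies that need not respect the group structure, we use the following rigidity theorem.

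\begin{theorem}[Bhattacharya--Schmidt, \cite{BhS03}]\label{thm:rigidity}
Let $d>1$, and let $\alpha,\alpha'$ be mixing actions of $\ZZ^d$ by automorphisms of zero-dimensional compact metrizable abelian groups. Suppose that the restriction of $\alpha$ to some subgroup of infinite index is expansive and has completely positive entropy. Then every measurable factor map from $\alpha$ to $\alpha'$ agrees almost everywhere with a continuous affine map.
\end{theorem}

\begin{theorem}\label{thm:shifts}
For every prime $p$, there are a finite abelian $p$-group $H$ and a computable family of reversible additive cellular automata $\Phi_n$ on $H^{\ZZ^3}$ such that the associated $\ZZ^4$-actions $\alpha_n$ are mixing and the following are equivalent:
\begin{enumerate}
\item $n\in E$,
\item $\alpha_n$ and $\alpha_*$ are conjugate by an isomorphism of compact groups,
\item $\alpha_n$ and $\alpha_*$ are topologically conjugate,
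\item $\alpha_n$ and $\alpha_*$ are measurably conjugate.
\end{enumerate}
In particular, all three kinds of conjugacy are undecidable for mixing abelian group shifts on $\ZZ^4$.
\end{theorem}

\begin{proof}
Put $B:=\ZZ[z_1^{\pm1},z_2^{\pm1},z_3^{\pm1}]$, and make the polynomial ring $C:=B[\omega]$ into a $B[u,v]$-algebra via
\[ u\longmapsto\omega^p-\omega-z_1,\qquad v\longmapsto p. \]
It is free of rank $p$ over $B[u,v]/\langle v-p\rangle$. Let $X_n:=C\otimes_{A[u,v]}M_n$. By Lemma~\ref{lem:MT}~(1), there is an explicit isomorphism of $B$-modules $X_n\cong B\otimes_\ZZ\widehat H$, where $\widehat H$ is a finite abelian $p$-group independent of $n$. So the dual group of $X_n$ is the full shift $H^{\ZZ^3}$ over the dual $H$ of $\widehat H$. As $\omega(\omega^{p-1}-1)=z_1+u$ and $u$ acts nilpotently, $\omega$ acts invertibly on $X_n$. Let $\Phi_n$ be the dual automorphism.

To see that $\alpha_n$ is mixing, note that
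\[ C/\fn C=\FF_p[\omega,(\omega^p-\omega)^{-1},z_2^{\pm1},z_3^{\pm1}] \]
is a domain which is integral over $B/pB$. An associated prime of $X_n$ contains $\fn C$, and by the $B$-module structure of $X_n$ it contracts to $pB$. It therefore equals $\fn C$. The elements $z_1=\omega^p-\omega$, $z_2$, $z_3$ and $\omega$ are multiplicatively independent in $C/\fn C$. Hence $\mu-1$ is injective on $X_n$ for every nontrivial Laurent monomial $\mu$ in them. Thus every nontrivial character has trivial stabilizer in $\ZZ^4$, and orthogonality of characters shows that $\alpha_n$ is mixing.

By Theorem~\ref{thm:tuples} and duality, (1) implies (2), which in turn implies (3). A topological conjugacy preserves the Haar measure, since this is the unique measure of maximal entropy of the full shift on $\ZZ^3$. So (3) implies (4).

Assume (4). The restriction of either action to $\ZZ^3$ is a full shift, so Theorem~\ref{thm:rigidity} applies to the conjugacy and to its inverse. The Haar measure has full support, so the two affine maps are everywhere equivariant and mutually inverse. The duals of their linear parts show that $X_n\cong X_*$ as $C$-modules. By Lemma~\ref{lem:MT}~(2), the tuples $T_n$ and $T_*$ are similar over $C/\fn C$. For $k:=\overline\FF_p$, Hensel's lemma gives a root of $\omega^p-\omega-z_1$ in $k[[z_1-1]]$, and hence a homomorphism of $A$-algebras $C/\fn C\to A_k$. Now $n\in E$ follows from Theorem~\ref{thm:tuples}.
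\end{proof}

\section{Consequences for metabelian groups}\label{sec:groups}

Finally, we form semidirect products of our modules with a free abelian group $Q$. Two things have to be arranged: the groups must be finitely presented, and isomorphisms between them must induce the identity on $Q$. For the first, we use the following criterion.

\begin{theorem}[Bieri--Strebel, \cite{BiS80}]\label{thm:tame}
Let $Q$ be a finitely generated abelian group and $X$ a finitely generated $\ZZ Q$-module. For a homomorphism $\chi:Q\to\RR$, put $Q_\chi:=\{q\in Q\mid\chi(q)\geq0\}$. If, for every $\chi\neq0$, the module $X$ is finitely generated over $\ZZ Q_\chi$ or over $\ZZ Q_{-\chi}$, then $X\rtimes Q$ is finitely presented.
\end{theorem}

\begin{convention}
Fix a prime $p$, a power $e>m$ of $p$, and monic irreducible polynomials $h_j\in\FF_p[z_j]$ of degrees $3,5,7$ for $j=1,2,3$. Put
\[ B_j:=\FF_p[z_j^{\pm1},h_j^{-1}],\qquad B:=B_1\otimes B_2\otimes B_3,\qquad\widetilde B:=B[u,v]/\fn^{m+1}. \]
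Since $h_1(1)\neq0$, there is a homomorphism of $A$-algebras $B\to A_{\FF_p}$. Let $Q$ be free abelian with basis $q_1,q_2,q_3,q_1',q_2',q_3'$, and map this basis to the units
\[ z_1,\quad z_2,\quad z_3,\quad h_1+u,\quad h_2+v,\quad h_3 \]
of $\widetilde B$. The image of $\ZZ Q$ contains $u$ and $v$. As these are nilpotent, it also contains all $h_j^{-1}$, so $\ZZ Q\to\widetilde B$ is surjective. The induced map $Q\to B^\times$ is injective.
\end{convention}

\begin{lemma}\label{lem:tame}
For every $\chi\neq0$, one of the rings $\ZZ Q_\chi$ and $\ZZ Q_{-\chi}$ maps onto $\widetilde B$.
\end{lemma}

\begin{proof}
Choose $j$ such that $\chi$ does not vanish on $\langle q_j,q_j'\rangle$. The element $(q_j')^e-h_j(q_j^e)\in\FF_pQ$ maps to zero in $\widetilde B$. Its Newton polygon is a triangle and so has no parallel edges. Replacing $\chi$ by $-\chi$ if necessary, we may therefore assume that $\chi$ attains its minimum on the polygon at a single vertex. Dividing by the corresponding term, we write $1\in\widetilde B$ as a linear combination of elements of $Q$ on which $\chi$ is positive. Multiplying any $q\in Q$ by a high power of this expression shows that its image lies in the image of $\ZZ Q_\chi$.
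\end{proof}

\begin{lemma}\label{lem:rigid}
The only ring automorphism $\theta$ of $B$ that preserves $Q\subseteq B^\times$ is the identity.
\end{lemma}

\begin{proof}
Every unit of $\overline\FF_p\otimes B$ is a product of three univariate rational functions, one in each variable. Put $f:=\theta(z_j)$, and let $\xi$ be a root of $h_j$. Both $f$ and $f-\xi$ are such units. Choose a variable $z_i$ on which $f$ depends. The factor of $f$ in $z_i$ has a zero $c\in\mathbb P^1(\overline\FF_p)$, and on the divisor $z_i=c$ the function $f-\xi$ restricts to the nonzero constant $-\xi$. Hence the factors of $f-\xi$ in the other two variables are constant, and $f$ depends on $z_i$ only.

The same holds for $\theta^{-1}$, so $\theta$ permutes the rings $B_j=B\cap\FF_p(z_j)$. Now $B_j$ is the coordinate ring of the projective line without three closed points, of degrees $1$, $1$ and $\deg h_j$. Thus $\theta$ preserves each $B_j$ and each pair $\{0,\infty\}$, so $\theta(z_j)$ is a constant multiple of $z_j^{\pm1}$. The constant is $1$, because $\theta(z_j)\in Q$. If the exponent were $-1$, then inversion would permute the roots of $h_j$. Their number is odd, so one of them would be $\pm1$, contrary to irreducibility.
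\end{proof}

\begin{theorem}\label{thm:groups}
The metabelian groups $G_n:=(B\otimes_AM_n)\rtimes Q$ have the following properties.
\begin{enumerate}
\item A finite presentation of $G_n$ can be computed from $n$.
\item The derived subgroup of $G_n$ is an elementary abelian $p$-group.
\item The group $G_n$ has a normal subgroup of index $e^6$ whose isomorphism type does not depend on $n$.
\item We have $G_n\cong G_*$ if and only if $n\in E$.
\end{enumerate}
In particular, the isomorphism problem for these groups is undecidable.
\end{theorem}

\begin{proof}
Write $X_n:=B\otimes_AM_n$, which is a $\widetilde B$-module.

(1) By Lemma~\ref{lem:tame} and Theorem~\ref{thm:tame}, the group $\widetilde B^{m+1}\rtimes Q$ is finitely presented. Fix a finite presentation on its standard generators. Adding the columns of $\Pi(T_n)$ as relators gives a presentation of $G_n$.

(2) The derived subgroup is contained in the $\FF_p$-vector space $X_n$.

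(3) Since $u^e=v^e=0$ in $\widetilde B$, the group $Q^e$ acts on $X_n$ by scalars in $B$. By Lemma~\ref{lem:MT}~(1), $X_n$ is free over $B$, of a rank independent of $n$. So $X_n\rtimes Q^e$ is the required subgroup.

(4) If $n\in E$, then $X_n\cong X_*$ by Theorem~\ref{thm:tuples}. Conversely, an isomorphism $G_n\to G_*$ maps $X_n$ onto $X_*$, as these are the sets of elements of finite order. It induces an automorphism $\theta$ of $Q$, and its restriction to $X_n$ is $\theta$-semilinear. Each of the two modules is killed by $\fn^{m+1}$ and maps onto $B^{m+1}$. Hence the radical of its annihilator in $\ZZ Q$ is the kernel of $\ZZ Q\to B$. Thus $\theta$ induces an automorphism of $B$, and Lemma~\ref{lem:rigid} shows that $\theta$ is the identity. The isomorphism $X_n\to X_*$ is therefore $\ZZ Q$-linear, and so $B[u,v]$-linear. By Lemma~\ref{lem:MT}~(2), the tuples $T_n$ and $T_*$ are similar over $B$, and hence over $A_{\FF_p}$. Theorem~\ref{thm:tuples} gives $n\in E$.
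\end{proof}

\end{document}
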